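\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{defi}{Definition}[section]
\newtheorem{example}[defi]{Example}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{rmk}[defi]{Remark}
\newtheorem{prop}[defi]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{Linear stability of magnetic stars: Stably stratified case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A fossil field is a steady magnetic field in a self-gravitating gas at rest. The stability of fossil fields which reach the stellar surface has so far rested on simulations and on special trial displacements. We prove that any regular, stably stratified star of ideal gas with $\gamma>4/3$ can carry a smooth steady field, equal to a nonzero dipole outside the star, which is linearly stable under all ideal MHD perturbations. Moreover, we prove that the explicit field of Prendergast, placed inside such a star, is linearly stable when it is weak.
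\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Formulation of the problem in Eulerian coordinates}

This paper deals with a perfectly conducting gas which is held together by its own gravity and surrounded by vacuum. In the region $\Omega(t)=\{\rho(t)>0\}\subset\R^3$, the density $\rho$, velocity $U$, pressure $p$ and magnetic field $B$ satisfy
\begin{equation}\label{mhd}
\begin{cases}
\partial_t\rho+\nabla\cdot(\rho U)=0,\\
\rho(\partial_tU+U\cdot\nabla U)+\nabla p+\rho\nabla\Phi=(\nabla\times B)\times B,\\
\partial_tp+U\cdot\nabla p+\gamma p\nabla\cdot U=0,\\
\partial_tB=\nabla\times(U\times B),\qquad \nabla\cdot B=0.
\end{cases}
\end{equation}
Here $\gamma$ is the adiabatic exponent, and the entropy need not be constant. The gravitational potential is
\[
\Phi=-\V\rho,\qquad \V\rho:=|x|^{-1}*\rho .
\]
In the vacuum, $\nabla\cdot B=0$, $\nabla\times B=0$ and $B\to0$ at infinity. The free surface $\partial\Omega(t)$ moves with the gas, $\rho$ and $p$ vanish on it, and $B$ is continuous across it. A \emph{magnetic star} is a steady solution with $U=0$ and $B\not\equiv0$, so that
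\begin{equation}\label{steady}
\nabla p+\rho\nabla\Phi=(\nabla\times B)\times B .
\end{equation}

\subsection{Background}

The fossil theory of stellar magnetism, which goes back to Cowling \cite{Cow45}, requires stable solutions of \eqref{steady} whose field is visible from outside. To prove that such solutions exist is a problem dating from the 1950s. Prendergast \cite{Pre} found an explicit confined field with linked poloidal and toroidal parts, but did not prove it stable. Since then the energy principle of Bernstein-Frieman-Kruskal-Kulsrud \cite{BFKK} has mostly produced instabilities. Tayler \cite{Tay73} treated toroidal fields, see also the recent work \cite{Gus}. Wright \cite{Wri}, Markey-Tayler \cite{MT} and Flowers-Ruderman \cite{FR} treated poloidal fields. Cowling \cite{Cow60} found Prendergast's field to be unstable in a neutrally stratified star.

For mixed fields, Wright \cite{Wri} and Tayler \cite{Tay80} studied how each part suppresses the instabilities of the other. Braithwaite-Spruit \cite{BS} and Braithwaite-Nordlund \cite{BN} observed in simulations that random fields in a stably stratified star relax to a long-lived ``twisted torus'' with a nearly dipolar exterior. Duez-Braithwaite-Mathis \cite{DBM} tested a confined field numerically. Akg\"un-Reisenegger-Mastrano-Marchant \cite{ARMM} evaluated the energy of a twisted torus on a particular family of displacements. Kaufman et al.\ \cite{Kau} found numerically a resistive instability of Prendergast's field, whose growth rate decreases with the resistivity. Existence theorems for magnetic stars, without stability, are due to Federbush-Luo-Smoller \cite{FLS} and Jang-Strauss-Wu \cite{JSW}.

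The closest result to ours is that of Gruzinov \cite{Gru}. He considered an incompressible star with two constant densities and argued, by a second order expansion in the shape of the interface, that there is an energy minimizer near a force-free field in the dense core. That field is bounded by a current sheet, is held by the density jump, and vanishes outside the core. He suggested that a small flux through the surface could be added without loss of stability.

In this paper we construct stable magnetic stars for the full system \eqref{mhd}, with a smooth field which crosses the surface. To our knowledge, stability under all displacements has not been proved before for a compressible magnetic star, nor for a fluid star with an exterior field. Our proof shares some features with the variational analysis of the $z$-pinch by Bian-Guo-Tice \cite{BGT}, as we explain after the main theorems.

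\section{Steady states and main results}

We write $x=(x_1,x_2,z)$, $r=|x|$, $s=(x_1^2+x_2^2)^{1/2}$, and use $\theta$, $\phi$ for the polar and azimuthal angles. We set $K=e_3\times x$ and $\BB_a=\{r<a\}$. The norms of $L^2(\R^3)$ and $L^2(\BB_a)$ are $\|\cdot\|$ and $\|\cdot\|_a$. For a radial function $f$ we put
\[
\dot f=f'/r,\qquad \mathcal Lf=f''+4f'/r .
\]

\subsection{The non-magnetic star}

\begin{defi}\label{star}
Let $P\in C^2(\R)\cap C^\infty(0,\infty)$, with $P=0$ on $(-\infty,0]$ and $P''>0$ on $(0,\infty)$. Let $\eta_0$ be a continuous radial function such that $\{\eta_0>0\}=\BB_R$ and $\eta_0-\V P'(\eta_0)$ is constant. We call $\rho_0=P'(\eta_0)$, $p_0=P(\eta_0)$ an admissible star if
\begin{equation}\label{schw}
\gamma>\frac43\qquad\text{and}\qquad \sup_{(0,\infty)}\Gamma<\gamma,\quad\text{where }\ \Gamma=\frac{(P')^2}{PP''} .
\end{equation}
\end{defi}

Such a star solves \eqref{steady} with $B=0$, and $\dot\eta_0<0$ on $[0,\infty)$. Since $\Gamma=d\log p_0/d\log\rho_0$, the second condition in \eqref{schw} is Schwarzschild's criterion. The polytropes $P=\eta_+^{n+1}$ with $1<n<5$ and $\gamma>\max\{4/3,1+1/n\}$ are admissible. They include the model $n=3$, $\gamma=5/3$ used in \cite{DBM}.

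We shall use twice the classical identity of Jacobi: if $y>0$ on $[t_1,t_2]$, then
\begin{equation}\label{jacobi}
\int_{t_1}^{t_2}\Big(\psi'^2+\frac{y''}{y}\psi^2\Big)dr=\int_{t_1}^{t_2}\Big(\psi'-\frac{y'}{y}\psi\Big)^2dr+\Big[\frac{y'}{y}\psi^2\Big]_{t_1}^{t_2}.
\end{equation}

\begin{lem}\label{nonradial}
If $\varphi\in\dot H^1(\R^3)$ has mean zero on the spheres $r=\mathrm{const}$, then $\|\nabla\varphi\|^2\ge4\pi\int P''(\eta_0)\varphi^2$. Equality holds only if $\varphi=e\cdot\nabla\eta_0$ for some $e\in\R^3$.
\end{lem}

\begin{proof}
The function $y=-r\eta_0'>0$ satisfies $y''=(2r^{-2}-4\pi P''(\eta_0))y$ and $|y'/y|\le C/r$. Let $Y$ be a normalized spherical harmonic of degree $\ell\ge1$ and $L=\ell(\ell+1)$. By \eqref{jacobi} and density, a component $r^{-1}\psi(r)Y$ of $\varphi$ contributes
\[
\int_0^\infty\Big[\Big(\psi'-\frac{y'}y\psi\Big)^2+\frac{L-2}{r^2}\psi^2\Big]dr
\]
to the difference of the two sides. For $\psi\ne0$ this vanishes only if $\ell=1$ and $\psi$ is a multiple of $y$.
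\end{proof}

\subsection{The equilibrium for the magnetic star}

Fix an admissible star and radii $0<r_0<r_1<r_2<R$. All currents will lie in $\overline\BB_{r_0}$.

\begin{defi}
Let $\lambda>0$. Let $f_0$ be a smooth function of $r^2$ for $0\le r\le r_0$, positive for $r<r_0$, with $f_0(r_0)=0$. We call $(f_0,\lambda)$ an admissible profile if, for some $c>0$,
\begin{equation}\label{H}
h_0:=\mathcal Lf_0+\lambda^2f_0\ge c\Big(f_0+\frac{f_0'^2}{f_0}\Big)\quad\text{on }[0,r_0).
\end{equation}
We extend $f_0$ and $h_0$ by zero, and for $e\in\R^3$ we set
\[
b^e=\nabla\times(f_0\,e\times x)+\lambda f_0\,e\times x .
\]
\end{defi}

We remark that \eqref{H} is impossible without the toroidal part of $b^e$. For $\lambda=0$ it would make $r^2f_0$ convex, whereas this function is positive and vanishes at both ends of $(0,r_0)$.

\begin{example}\label{ex}
(I) Let $j_1,j_2$ be the spherical Bessel functions and let $\lambda r_0\approx5.763$ be the first positive zero of $j_2$. Put
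\[
f_0=\frac1{\lambda^2}\Big(1-\frac{r_0\,j_1(\lambda r)}{r\,j_1(\lambda r_0)}\Big).
\]
Since $(j_1(t)/t)'=-j_2(t)/t$ and $j_1(\lambda r_0)<0$, this function decreases to a double zero at $r_0$. Also $h_0=1$ in $\BB_{r_0}$, so \eqref{H} holds. The Lipschitz field $b^{e_3}$ is Prendergast's field.

(II) Let $f_0$ be smooth and positive on $[0,r_0)$, constant near $0$, and equal to $\exp\{-(r_0-r)^{-1}\}$ near $r_0$. Both $\mathcal Lf_0$ and $f_0'^2/f_0$ are asymptotic to $(r_0-r)^{-4}f_0$ at $r_0$. Hence \eqref{H} holds for all large $\lambda$.
\end{example}

We now open some field lines in case (II). Fix such a profile, and a smooth radial $f_1>0$ which is constant near $0$ and equals $r^{-3}$ for $r\ge r_0/2$. Fix a smooth $\vartheta:\R\to[0,1]$ with $\vartheta=0$ on $(-\infty,-\frac12]$ and $\vartheta=1$ on $[-\frac14,\infty)$. For small $\delta>0$ define the \emph{twisted torus} $b$ by
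\begin{equation}\label{torus}
\begin{gathered}
f=f_0+\delta f_1,\qquad \Psi=s^2f,\qquad I(t)=\lambda\int_0^t\vartheta\Big(\frac{\log t'}{|\log\delta|}\Big)dt',\\
b=\nabla\times(fK)+s^{-2}I(\Psi)K .
\end{gathered}
\end{equation}
The general form of $b$ is the usual one, see \cite{ARMM}; what matters here is the choice of $f$ and $I$. From now on $c$ and $C$ do not depend on $\delta$, while $c_\delta$ and $C_\delta$ may. We have
\begin{equation}\label{I}
0\le I'\le\lambda,\qquad 0\le\lambda t-I(t)\le\lambda\min\{t,\delta^{1/4}\},\qquad |I''(t)|\le\frac{C}{t\,|\log\delta|}.
\end{equation}
The function $I(\Psi)$ is supported in $T=\{\Psi\ge\delta^{1/2}\}$. Since $s^2f_1$ is bounded, $f\le2f_0$ on $T$, and $T$ is a compact subset of $\BB_{r_0}\cap\{s>0\}$. Thus $b\in C^\infty(\R^3)$, $\nabla\cdot b=0$, and
\begin{equation}\label{dipole}
b=\delta\,\frac{3zx-r^2e_3}{r^5}\qquad\text{for }r\ge r_0 .
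\end{equation}
By \eqref{I}, $b\to b^{e_3}$ uniformly as $\delta\to0$.

To treat both fields at once, we let \emph{the case $\delta=0$} mean Prendergast's field. In that case $f=f_0$ is taken from Example \ref{ex}(I), $I(t)=\lambda t$, $b=b^{e_3}$, and $I'(\Psi)$ stands for $\lambda\mathbf 1_{\BB_{r_0}}$.

\begin{lem}\label{current}
Let $h=\mathcal Lf+s^{-2}II'(\Psi)$. Then
\begin{equation}\label{curl}
x\cdot b=2fz,\qquad b_3=2f+s^2\dot f,\qquad K\times b=\nabla\Psi,\qquad \nabla\times b=I'(\Psi)b-hK .
\end{equation}
For $\delta=0$ we have $h=\mathbf 1_{\BB_{r_0}}$. For small $\delta>0$, the function $h$ is smooth, supported in $\overline\BB_{r_0}\setminus\{0\}$, and $|h|\le C$. As $\delta\to0$ it tends to $h_0$, locally uniformly in $\BB_{r_0}\cap\{s>0\}$. Moreover there are $0<r_-<r_+<r_0$, independent of $\delta$, such that
\begin{equation}\label{hsign}
h\ge\tfrac12h_0\ \text{ for }r\ge r_+,\qquad \{h<0\}\subset Z:=\{r_-\le r\le r_+,\ \Psi\le\delta^{1/8}\}.
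\end{equation}
\end{lem}

\begin{proof}
The identities \eqref{curl} follow from
\begin{gather*}
\nabla\times(fK)=2fe_3+\dot f(r^2e_3-zx),\qquad \nabla\times\nabla\times(fK)=-(\mathcal Lf)K,\\
\nabla\times(I(\Psi)\nabla\phi)=I'(\Psi)\nabla\times(fK).
\end{gather*}
Let $\delta>0$. Choose $r_-$ so that $f_0$ and $f_1$ are constant for $r\le r_-$. Choose $r_+>r_0/2$ so that $\mathcal Lf_0\ge\lambda^2f_0$ for $r\ge r_+$. Since $\mathcal Lr^{-3}=0$ and $0\le s^{-2}II'\le\lambda^2f$, we get $|h|\le C$, $h\ge0$ for $r\le r_-$, and $h\ge\mathcal Lf_0\ge h_0/2$ for $r\ge r_+$. Where $\Psi\ge\delta^{1/8}$ we have $I'=\lambda$ and $s^{-2}\le C\delta^{-1/8}$, so \eqref{I} gives $|h-h_0|\le C\delta^{1/8}$. As $h_0\ge c$ for $r\le r_+$, the remaining claims follow.
\end{proof}

By \eqref{curl}, the Lorentz force of $b$ is $-h\nabla\Psi$. The next lemma balances it exactly.

\begin{lem}\label{equil}
Let $\delta\ge0$ be small. For all small $\ep>0$ there is a magnetic star
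\begin{equation}\label{eq}
B=\ep b,\qquad \rho=P'(\eta)+\ep^2\rho_1,\qquad p=P(\eta)+\ep^2p_1,\qquad \nabla\Phi=-\nabla\eta,
\end{equation}
which occupies $\Omega=\{\eta>0\}$. The functions $\eta$, $\rho_1$, $p_1$ are axisymmetric and even in $z$, the last two are supported in $\BB_{r_1}$, and
\begin{equation}\label{eqbound}
\|\rho_1\|_{C^2}+\|p_1\|_{C^{1,1}}\le C_\delta,\qquad \|\eta-\eta_0\|_{C^1(\R^3)}+\|\eta-\eta_0\|_{C^3(\overline\BB_{r_2})}\le C_\delta\ep^2 .
\end{equation}
\end{lem}

For $\delta=0$ we simply take $\eta=\eta_0$, $\rho_1=0$ and $p_1=-\Psi$. The case $\delta>0$ is proved in the Appendix.

\subsection{Perturbed ideal MHD system and main results}

Let $\xi$ be the displacement of the gas and $\ep Q$ the perturbation of the field. The linearization of \eqref{mhd} at \eqref{eq} is
\begin{equation}\label{lin}
\begin{cases}
\rho\,\partial_{tt}\xi=\nabla(\xi\cdot\nabla p+\gamma p\nabla\cdot\xi)+\nabla\cdot(\rho\xi)\nabla\Phi-\rho\nabla\V[\nabla\cdot(\rho\xi)]&\\
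\qquad\qquad+\ep^2\big[(\nabla\times b)\times Q+(\nabla\times Q)\times b\big]&\text{in }\Omega,\\
Q=\nabla\times(\xi\times b)&\text{in }\Omega,\\
\nabla\cdot Q=0,\quad\nabla\times Q=0&\text{in }\R^3\setminus\overline\Omega,
\end{cases}
\end{equation}
where $Q\in L^2(\R^3)$ is continuous across $\partial\Omega$.

{\bf Notations:} Given any $\xi\in C^1(\overline\Omega;\R^3)$, we define $Q$ by the last two lines of \eqref{lin} and the continuity of its normal component. Thus $\nabla\cdot Q=0$ in $\R^3$. The energy is $E=E^g+\ep^2E^m$, where
\begin{align}
E^g[\xi]&=\int_\Omega\Big\{\gamma p(\nabla\cdot\xi)^2+(\xi\cdot\nabla p)\nabla\cdot\xi-\big(\xi\cdot\nabla\Phi+\V[\nabla\cdot(\rho\xi)]\big)\nabla\cdot(\rho\xi)\Big\},\label{Eg}\\
E^m[\xi]&=\|Q\|^2+\int_\Omega(\nabla\times b)\cdot(\xi\times Q).\label{Em}
\end{align}
We recall from \cite{BFKK} the standard fact that the force in \eqref{lin} is symmetric, with quadratic form $-E$. Hence regular solutions conserve $\int\rho|\partial_t\xi|^2+E[\xi]$. Euclidean motions map steady states to steady states, so each rigid displacement $\zeta=a+\omega\times x$ is a stationary solution of \eqref{lin}. By symmetry of the force,
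\begin{equation}\label{rigid}
E[\xi-\zeta]=E[\xi].
\end{equation}
We measure $\xi$ by the perturbations of density, pressure and field which it produces:
\[
[\xi]^2=\int_\Omega\Big\{|\nabla\cdot(\rho\xi)|^2+|\xi\cdot\nabla p+\gamma p\nabla\cdot\xi|^2\Big\}+\ep^2\|Q\|^2 .
\]

\begin{thm}\label{main}
Take any admissible star, and let $b$ be the twisted torus \eqref{torus}. There is $\delta_0>0$ such that for each $\delta\in(0,\delta_0)$ there are $\ep_0,c_\delta>0$ with the following property. For $0<\ep<\ep_0$, the magnetic star \eqref{eq} satisfies
\begin{equation}\label{coercive}
E[\xi]\ge c_\delta\inf_{\zeta\ \mathrm{rigid}}[\xi-\zeta]^2\qquad\text{for all }\xi\in C^1(\overline\Omega;\R^3).
\end{equation}
Its field is smooth in $\R^3$ and is a nonzero dipole outside the star.
\end{thm}

\begin{thm}\label{prend}
Take any admissible star, and let $b$ be Prendergast's field in $\BB_{r_0}$. For all small $\ep>0$, the explicit magnetic star $(\rho,p,B)=(\rho_0,\,p_0-\ep^2\Psi,\,\ep b)$ satisfies \eqref{coercive}.
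\end{thm}

\begin{rmk}
In both cases \eqref{lin} has no growing mode. For every regular solution, the kinetic energy and $\inf_\zeta[\xi(t)-\zeta]^2$ are bounded for all time by a multiple of the initial energy. No symmetry is imposed on $\xi$, the surface is free, and the perturbation of gravity is kept.
\end{rmk}

\begin{rmk}
The theorems concern the linearized ideal equations, so they do not conflict with the resistive instability in \cite{Kau}. The thresholds $\delta_0$ and $\ep_0$ come from compactness arguments and are not explicit. In Theorem \ref{main} the surface field is small compared with the interior field.
\end{rmk}

Two steps of our proof have analogues in \cite{BGT}. The first is to complete squares, mode by mode, until the only dangerous terms involve the radial displacement. The second is to control such terms near a degenerate edge by a weighted Hardy inequality, obtained by integrating the equilibrium profile by parts. In the $z$-pinch nothing opposes the radial term, and it produces the instability. In a star it is opposed by buoyancy, which controls $x\cdot\xi$ and $\nabla\cdot\xi$ with constants independent of $\ep$.

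It remains to deal with horizontal motions, which cost no gas energy. The key observation is Lemma \ref{decomp}: up to terms controlled by buoyancy,
\[
E^m\approx\|Q\|^2-\int I'(\Psi)(\xi\times b)\cdot Q+2\int hf\xi_3^2,\qquad 2f\xi_3\approx-x\cdot Q .
\]
When $I'$ is constant, the second term is the helicity of $Q$, as in Woltjer's principle \cite{Wol}, and the third penalizes the radial field. The sum of the three is an exact sum of squares (Proposition \ref{squares}). This may be viewed as an energy-Casimir argument \cite{HMRW} for motions along spheres, whose role in stratified stars was stressed by Reisenegger \cite{Rei}.

Open field lines cause two difficulties. First, $I'$ must fall from $\lambda$ to $0$, which creates a non-compact term containing $I''$. Second, $h$ becomes negative near the axis. The Hardy inequality of Lemma \ref{hardy}, which is uniform in $\delta$, and the logarithmic cutoff in \eqref{torus} make both errors small.

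\section{Variational problems for the magnetic energy}

In this section $\xi\in C^1(\overline\BB_{r_2};\R^3)$, and $Q\in L^2(\R^3)$ is any divergence-free field equal to $\nabla\times(\xi\times b)$ in $\BB_{r_2}$. Nothing depends on $\ep$. We put
\begin{gather*}
u=x\cdot\xi,\qquad w=\xi_3,\qquad D=\nabla\cdot\xi,\qquad X=\xi\cdot\nabla\Psi,\\
\M^2=\|Q\|^2+2\int h_+fw^2,\qquad \N^2=\|u\|_{r_1}^2+\|D\|_{r_1}^2,
\end{gather*}
where $h_\pm=\max\{\pm h,0\}$. Let $A\in\dot H^1(\R^3)$ solve $\nabla\times A=Q$, $\nabla\cdot A=0$. Then $\|A\|_{H^1(\BB_R)}\le C\|Q\|$.

\subsection{Decomposition of the energy}

For any smooth $g$ we have $Q\cdot\nabla g=b\cdot\nabla(\xi\cdot\nabla g)-\nabla\cdot(\xi\,b\cdot\nabla g)$. Taking $g=r^2/2$, $z$ and $\Psi$, and using \eqref{curl}, we obtain
\begin{align}
x\cdot Q&=b\cdot\nabla u-2fw-2z(\dot fu+fD),\label{i1}\\
b\cdot\nabla w&=Q_3-2z\dot fw+\beta u+b_3D,\qquad\beta:=4\dot f+s^2\ddot f,\label{i2}\\
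b\cdot\nabla X&=Q\cdot\nabla\Psi,\qquad X=b_3u-2fzw.\label{i3}
\end{align}

\begin{lem}\label{decomp}
It holds that
\begin{equation}\label{dec}
E^m=\|Q\|^2-\int I'(\Psi)(\xi\times b)\cdot Q+2\int hfw^2+\mathcal R,
\end{equation}
where
\[
\mathcal R=\int w\,(u\,b\cdot\nabla h+2hfzD)+\int hu\,(2Q_3+\beta u+b_3D).
\]
For $\delta=0$ the term $b\cdot\nabla h$ is absent.
\end{lem}

\begin{proof}
Since $K\times\xi=wx-ue_3$, \eqref{curl} gives
\[
(\nabla\times b)\cdot(\xi\times Q)=-I'(\Psi)(\xi\times b)\cdot Q+huQ_3-hw\,x\cdot Q .
\]
Let $m\in C_c^1(\BB_{r_2})$. We multiply \eqref{i1} by $-mw$, integrate the term $b\cdot\nabla u$ by parts and insert \eqref{i2}. The two terms containing $z\dot fuw$ cancel, and
\begin{equation}\label{weight}
-\int mw\,x\cdot Q=2\int mfw^2+\int w\,(u\,b\cdot\nabla m+2mfzD)+\int mu\,(Q_3+\beta u+b_3D).
\end{equation}
Now take $m=h$. For $\delta=0$ we integrate over $\BB_{r_0}$, and no boundary term appears because $b=0$ on $\partial\BB_{r_0}$.
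\end{proof}

The same identity controls $w$. The function $k$ below will later account for the fact that the level surfaces of $\Phi$ are not exactly spheres.

\begin{lem}\label{wlem}
Let $\delta>0$ and $0<a<a'\le r_2$. If $\|k\|_{C^1(\overline\BB_{a'})}$ is small enough, depending on $\delta$, then
\[
\|fw\|_a\le C\|Q\|+C_\delta\big(\|u+kw\|_{a'}+\|D\|_{a'}\big).
\]
\end{lem}

\begin{proof}
Take $\chi\in C_c^\infty(\BB_{a'})$ with $0\le\chi\le1$ and $\chi=1$ on $\BB_a$. Put $\tilde u=u+kw$ and $N=\|\tilde u\|_{a'}+\|D\|_{a'}$. We use \eqref{weight} with $m=f\chi^2$ and $u=\tilde u-kw$. Note that $|b\cdot\nabla m|\le C\chi$. The only term quadratic in $w$ without a factor $\chi^2$ is
\[
-\int kw^2\,b\cdot\nabla m=\int m\,(w^2\,b\cdot\nabla k+2kw\,b\cdot\nabla w),
\]
and we estimate it by \eqref{i2}. This gives
\[
2\|\chi fw\|^2\le R\|\chi fw\|\,\|Q\|+CN\big(\|\chi w\|+\|Q\|+N\big)+C\|k\|_{C^1}\big(\|\chi w\|^2+\|Q\|^2\big).
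\]
Since $f\ge c\delta$ on $\BB_R$, Young's inequality finishes the proof.
\end{proof}

\subsection{Variational problem for a confined field}

\begin{prop}\label{squares}
Let $(f_0,\lambda)$ be an admissible profile. Every divergence-free $Q\in L^2(\R^3)$ satisfies
\begin{equation}\label{limit}
\|Q\|^2+\int_{\BB_{r_0}}\frac{h_0}{2f_0}(x\cdot Q)^2\ \ge\ \lambda\int_{\BB_{r_0}}A\cdot Q .
\end{equation}
Equality holds only if $Q=b^e$ for some $e\in\R^3$.
\end{prop}

\begin{proof}
We may assume that the left side is finite. Let $Y$ run over an orthonormal basis of real spherical harmonics of degrees $\ell\ge1$, and put $L=\ell(\ell+1)$ and $\mathbf Y=r^{-1}\nabla Y\times x$. The poloidal-toroidal expansion \cite[Appendix III]{Cha} reads
\[
Q=\sum_Y\big\{\nabla\times(\psi\mathbf Y)+\tau\mathbf Y\big\},\qquad x\cdot Q=\sum_Y\frac{L\psi}{r}Y,
\]
with $\psi=\psi_Y(r)$ and $\tau=\tau_Y(r)$, and
\[
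\|Q\|_{r_0}^2=\sum_YL\int_0^{r_0}\Big(\psi'^2+\frac L{r^2}\psi^2+\tau^2\Big)dr .
\]
The second term of \eqref{limit} equals $\sum L^2\int_0^{r_0}\frac{h_0}{2f_0}\psi^2dr$. By \eqref{H}, $h_0/f_0\ge c\,|(\log f_0)'|^2$, which is not integrable near $r_0$. Therefore $\psi(r_0)=0$ for every $Y$, and $Q$ is tangent to $\partial\BB_{r_0}$. So we may replace $A$ in \eqref{limit} by any other vector potential of $Q$ in $\BB_{r_0}$. The choice $\sum(\psi\mathbf Y+\tau Yx/r)$ gives
\[
\int_{\BB_{r_0}}A\cdot Q=2\sum_YL\int_0^{r_0}\psi\tau\,dr .
\]

Now let $y=r^2f_0$, so that $y''/y=2r^{-2}+h_0/f_0-\lambda^2$. By \eqref{H}, $\psi y'/y\in L^2(0,r_0)$. By Hardy's inequality, $\psi/\min\{r,r_0-r\}\in L^2(0,r_0)$. Hence the boundary terms in \eqref{jacobi} tend to zero along suitable sequences $t_1\to0$ and $t_2\to r_0$. The difference of the two sides of \eqref{limit} is then
\[
\int_{r>r_0}|Q|^2+\sum_YL\int_0^{r_0}\Big\{(\tau-\lambda\psi)^2+\Big(\psi'-\frac{y'}y\psi\Big)^2+(L-2)\Big(\frac1{r^2}+\frac{h_0}{2f_0}\Big)\psi^2\Big\}dr .
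\]
This is nonnegative. If it vanishes, then $Q=0$ for $r>r_0$, only $\ell=1$ occurs, each $\psi$ is a multiple of $y$, and $\tau=\lambda\psi$. This means that $Q=b^e$.
\end{proof}

\subsection{Variational problem with open field lines}

We begin with a Hardy inequality along the field lines.

\begin{lem}\label{hardy}
For small $\delta>0$ it holds that
\begin{equation}\label{har}
\int h_0fw^2+\int\frac{f_0X^2}{\Psi+\delta}\le C\M^2+C_\delta\N^2 .
\end{equation}
\end{lem}

\begin{proof}
We have $h_0\le Cf$ for $r\le r_+$ and $h_0\le2h$ for $r\ge r_+$. So the bound on the first integral follows from Lemma \ref{wlem} with $k=0$ and $(a,a')=(r_0,r_1)$. By \eqref{i3} it implies
\begin{equation}\label{hX}
\int\frac{h_0}fX^2\le C\M^2+C_\delta\N^2 .
\end{equation}
Put $\chi=f_0/f$ and $n_0=f_0+|f_0'|$. Recall that $f_0$ and $f_1$ are constant near $0$, and that $|f_1'|\le Cf_1$. Together with \eqref{H}, this gives
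\begin{equation}\label{n0}
n_0\le Ch_0,\qquad n_0^2\le Ch_0f,\qquad \chi|\dot f|\le Cn_0,\qquad f|\dot\chi|\le C\delta n_0/f .
\end{equation}
The integral of $b\cdot\nabla\big(z\chi X^2/(\Psi+\delta)\big)$ is zero. Since $b\cdot\nabla\Psi=0$, \eqref{curl} and \eqref{i3} yield
\[
2\int\frac{f_0X^2}{\Psi+\delta}=-\int\frac{\chi s^2\dot f+2fz^2\dot\chi}{\Psi+\delta}X^2-2\int\frac{z\chi X\,Q\cdot\nabla\Psi}{\Psi+\delta}.
\]
We have $s^2/(\Psi+\delta)\le1/f$ and $|\nabla\Psi|\le2fs+s^2|f'|$. Hence \eqref{n0} shows that
\[
\frac{|\chi s^2\dot f+2fz^2\dot\chi|}{\Psi+\delta}\le C\frac{h_0}f,\qquad
\frac{\chi|\nabla\Psi|}{\Psi+\delta}\le2\Big(\frac{f_0}{\Psi+\delta}\Big)^{1/2}+C\Big(\frac{h_0}f\Big)^{1/2}.
\]
Young's inequality and \eqref{hX} now give \eqref{har}.
\end{proof}

Next we replace $\xi\times b$ in \eqref{dec} by the potential $A$, which depends compactly on $Q$.

\begin{lem}\label{reduce}
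Let $\kappa>0$. Assume that $\delta=0$, or that $\delta>0$ is small depending on $\kappa$. Then
\begin{equation}\label{red}
E^m\ge(1-\kappa)\M^2-\int I'(\Psi)A\cdot Q-C_{\delta,\kappa}\N^2,\qquad \int I'(\Psi)A\cdot b=0 .
\end{equation}
\end{lem}

\begin{proof}
In $\BB_{r_1}$ we can write $\xi\times b=A+\nabla\varphi$ with $\varphi\in H^2$. Taking the scalar product with $b$ and with $K$, we find
\begin{equation}\label{gauge}
b\cdot\nabla\varphi=-b\cdot A,\qquad \partial_\phi\varphi=-X-K\cdot A .
\end{equation}
The field $I'(\Psi)b$ is divergence-free and compactly supported, so the identity in \eqref{red} follows.

If $\delta=0$, then $I'(\Psi)Q$ is also divergence-free, so $\nabla\varphi$ does not contribute to \eqref{dec}. Also $h\ge0$ and $|\mathcal R|\le C\N(\M+\N)$. This proves \eqref{red}.

Let $\delta>0$. By Lemma \ref{decomp},
\[
E^m=\M^2-\int I'(\Psi)A\cdot Q+\mathcal R-2\int h_-fw^2+\mathcal S,\qquad \mathcal S=\int I''(\Psi)\,\varphi\,Q\cdot\nabla\Psi .
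\]
Lemma \ref{wlem} with $k=0$ gives $|\mathcal R|\le C_\delta\N(\M+\N)$. Let a bar denote the average over $\phi$. We write $\varphi=\bar\varphi+\tilde\varphi$, and accordingly $\mathcal S=\bar{\mathcal S}+\tilde{\mathcal S}$.

{\bf Step 1: The negative part of $h$.} On the set $Z$ of \eqref{hsign} we have $f_0\ge c$. Hence $s^2\le C\delta^{1/8}$ and $|z|\ge r_-/2$ there, and \eqref{i3} gives $|w|\le C(|X|+|u|)$. Also $1\le C\delta^{1/8}f_0/(\Psi+\delta)$ on $Z$. By Lemma \ref{hardy},
\[
\int h_-fw^2\le C\int_Z(X^2+u^2)\le C\delta^{1/8}\M^2+C_\delta\N^2 .
\]

{\bf Step 2: The axisymmetric part of $\varphi$.} Averaging commutes with $b\cdot\nabla$. By \eqref{i3}, \eqref{gauge} and an integration by parts,
\[
\bar{\mathcal S}=\int g\,\xi\cdot\nabla\Psi,\qquad g=I''(\Psi)\,\overline{b\cdot A}.
\]
The function $g$ is axisymmetric, supported in $T$, and $\|g\|_{H^1}\le C_\delta\|Q\|$. Put
\[
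G(r,\theta)=\int_0^\theta g\,\partial_\theta\Psi\,d\theta',\qquad G_1=\frac{g\,\partial_r\Psi-\partial_rG}{r}.
\]
Then $g\nabla\Psi=\nabla G+G_1x$, and $G$, $G_1$ are supported in $\BB_{r_0}$. Since $T$ stays away from the axis, $\|G\|_{H^1}+\|G_1\|\le C_\delta\|Q\|$. Therefore
\[
|\bar{\mathcal S}|=\Big|\int(G_1u-GD)\Big|\le C_\delta\M\N .
\]

{\bf Step 3: The rest of $\varphi$.} On $T$ we have $s^{-2}=f/\Psi\le4f_0/(\Psi+\delta)$. Wirtinger's inequality in $\phi$, \eqref{gauge} and Lemma \ref{hardy} give
\begin{equation}\label{wirt}
\|\tilde\varphi/s\|_{L^2(T)}\le\|X/s\|_{L^2(T)}+\|A\|_{r_0}\le C\M+C_\delta\N .
\end{equation}
By \eqref{i1},
\[
Q\cdot\nabla\Psi=2f\big(x_1Q_1+x_2Q_2-s^2\dot fw\big)+s^2\dot f\,\big(b\cdot\nabla u-2z\dot fu-2zfD\big).
\]
Since $f\le2f_0$ on $T$, \eqref{n0} gives $\dot f^2\le Ch_0f$ there. By \eqref{I}, \eqref{har} and \eqref{wirt}, the first group of terms contributes to $|\tilde{\mathcal S}|$ at most
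\[
\frac C{|\log\delta|}\int_T\frac{|\tilde\varphi|}s\big(|Q|+(h_0f)^{1/2}|w|\big)\le\frac C{|\log\delta|}\M^2+C_\delta\N^2 .
\]
In the second group we integrate $b\cdot\nabla u$ by parts. We have $\|b\cdot\nabla\tilde\varphi\|_{r_0}\le C\|Q\|$ by \eqref{gauge}, so this group contributes at most $C_\delta\N(\M+\N)$.

Adding the three steps and using Young's inequality, we obtain \eqref{red}.
\end{proof}

\begin{prop}\label{mag}
There is $\delta_0>0$ such that the following holds for each $\delta\in[0,\delta_0)$. If
\begin{equation}\label{orth}
\int Q\cdot b^{e_1}=\int Q\cdot b^{e_2}=0,
\end{equation}
then $E^m\ge c_\delta\M^2-C_\delta\N^2$.
\end{prop}

\begin{proof}
Suppose that the conclusion fails along a sequence $\delta_j\downarrow0$, or for $\delta_j\equiv0$. Choose $\kappa_j\downarrow0$ such that Lemma \ref{reduce} applies to $(\delta_j,\kappa_j)$. There are $\xi_j$, $Q_j$ which satisfy \eqref{orth} and
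\[
E^m<\kappa_j\M_j^2-(C_{\delta_j,\kappa_j}+j)\N_j^2 .
\]
By \eqref{red},
\[
(1-2\kappa_j)\M_j^2+j\N_j^2<\int I_j'(\Psi_j)A_j\cdot Q_j\le C\|Q_j\|^2 .
\]
Thus $Q_j\neq0$ for large $j$, and we normalize $\M_j=1$. Then $\N_j\to0$. Along a subsequence, $Q_j\rightharpoonup Q$ in $L^2(\R^3)$ and $A_j\to A$ in $L^2(\BB_{r_0})$. Since $I_j'(\Psi_j)\to\lambda\mathbf 1_{\BB_{r_0}}$ boundedly and almost everywhere, we obtain
\begin{equation}\label{lim1}
\lambda\int_{\BB_{r_0}}A\cdot Q\ge1,\qquad \int A\cdot b^{e_3}=0 .
\end{equation}
By \eqref{i1} and $\N_j\to0$, we have $2f_jw_j\to-x\cdot Q$ in distributions on $\BB_{r_0}$. On a compact subset of $\BB_{r_0}\cap\{s>0\}$ we have $h_j/f_j\to h_0/f_0>0$ uniformly, so there the convergence is also weak in $L^2$. Lower semicontinuity and exhaustion give
\[
\|Q\|^2+\int_{\BB_{r_0}}\frac{h_0}{2f_0}(x\cdot Q)^2\le\liminf_{j\to\infty}\M_j^2=1 .
\]
Hence equality holds in \eqref{limit}, and $Q=b^e$. Rotation invariance gives $\int b^e\cdot b^{e'}=\|b^{e_3}\|^2\,e\cdot e'$, so \eqref{orth} shows that $Q$ is a multiple of $b^{e_3}$. The two statements in \eqref{lim1} now contradict each other.
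\end{proof}

\section{Analysis of the total energy for weak fields}

In this section we first show that the gas energy controls $\N$, and then prove the main theorems. Let $\eta$ be close to $\eta_0$ in $C^1(\R^3)$, let $\Omega=\{\eta>0\}$ and $\xi\in C^1(\overline\Omega;\R^3)$. With $P$ and $\Gamma$ evaluated at $\eta$, put
\begin{gather*}
v=\xi\cdot\nabla\eta,\qquad \mu=\nabla\cdot(P'\xi)=P''v+P'D,\\
\F^2=\int_\Omega\big(\gamma PD^2+2P'vD+P''v^2\big)=\int_\Omega\Big((\gamma-\Gamma)PD^2+\frac{\mu^2}{P''}\Big).
\end{gather*}
We extend $\mu$ by zero. By \eqref{schw},
\begin{equation}\label{Fc}
\|D\|_{r_2}+\|v\|_{r_2}+\|\mu\|\le C\F .
\end{equation}
The next statement is a coercive form of the classical stability theorem for gaseous stars, see \cite{Leb, LW}. We prove it because we need it for nonspherical $\eta$.

\begin{prop}\label{gas}
There is $c>0$ such that, if $\|\eta-\eta_0\|_{C^1(\R^3)}\le c$ and $\int P'(\eta)\xi=0$, then
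\[
\F^2-\int\mu\V\mu\ge c\,\F^2 .
\]
\end{prop}

\begin{proof}
Otherwise there are $\eta_j\to\eta_0$ and $\xi_j$ with $\F_j=1$ and $\liminf\int\mu_j\V\mu_j\ge1$. Along a subsequence, $\mu_j\rightharpoonup\mu$ in $L^2(\R^3)$ and $(D_j,v_j)\rightharpoonup(D,v)$ in $L^2_{loc}(\BB_R)$. The limit $\mu$ is supported in $\overline\BB_R$, equals $P''(\eta_0)v+\rho_0D$ in $\BB_R$, and satisfies $\int\mu=0$ and $\int x\mu=0$. By lower semicontinuity and the compactness of $\V$ on bounded sets,
\begin{equation}\label{contra}
\int_{\BB_R}\Big((\gamma-\Gamma)p_0D^2+\frac{\mu^2}{P''}\Big)\le1\le\int\mu\V\mu .
\end{equation}
Here and below $P$ and $\Gamma$ are evaluated at $\eta_0$. Let $\mu_*$, $D_*$, $v_*$ be the spherical means and $\mu_\perp=\mu-\mu_*$. The first integral in \eqref{contra} minus the last one splits as $W_\perp+W_*$, the contributions of the nonradial and the radial parts. We show that both are nonnegative, and that they both vanish only if $\mu=0$. This contradicts \eqref{contra}.

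{\bf The nonradial part.} With $\varphi=\V\mu_\perp$,
\[
W_\perp\ge\int_{\BB_R}\frac{\mu_\perp^2}{P''}-\int\mu_\perp\varphi=\int_{\BB_R}\frac{(\mu_\perp-P''\varphi)^2}{P''}+\frac1{4\pi}\|\nabla\varphi\|^2-\int P''\varphi^2 .
\]
By Lemma \ref{nonradial} this is nonnegative, and it is zero only if $\mu_\perp=e\cdot\nabla\rho_0$. In that case $\int x\mu=0$ forces $e=0$.

{\bf The radial part.} Put $\sigma(r)=r^{-2}\int_0^rt^2D_*\,dt$. If $G\in C^1(\R)$ vanishes near $(-\infty,0]$, then $\int\big(G(\eta_j)D_j+G'(\eta_j)v_j\big)=0$. Passing to the limit gives $\int G'(\eta_0)(v_*-\eta_0'\sigma)=0$. Hence
\[
v_*=\eta_0'\sigma,\qquad \mu_*=r^{-2}(r^2\rho_0\sigma)',\qquad \int\mu_*\V\mu_*=4\pi\int\rho_0^2\sigma^2 .
\]
Since $\Delta p_0=\rho_0'\eta_0'-4\pi\rho_0^2$, the quantity $W_*$ is the integral over $\BB_R$ of
\begin{multline*}
\gamma p_0D_*^2+2p_0'\sigma D_*+(\Delta p_0)\sigma^2\\
=\Big(\gamma-\frac43\Big)p_0D_*^2+\frac43p_0\Big(\sigma'-\frac\sigma r\Big)^2+\frac1{r^2}\big[(r^2p_0'+4rp_0)\sigma^2\big]'.
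\end{multline*}
The last term integrates to zero. Indeed, $r\sigma^2\le\int_0^rt^2D_*^2\,dt\to0$ as $r\to0$. As $r\to R$ we use $\int\mu=0$ to get
\[
(r^2\rho_0\sigma)^2\le C\int_r^R\frac{\mu_*^2}{P''}\,dt\int_r^RP''\,dt=o(\rho_0(r)).
\]
So $\rho_0\sigma^2\to0$, while $p_0+|p_0'|\le C\rho_0$. Therefore $W_*\ge0$, and $W_*=0$ implies $D_*=0$, $\sigma=0$ and $\mu_*=0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{prend}]
We first normalize $\xi$ by means of \eqref{rigid}. Subtracting a constant vector, we arrange that $\int P'(\eta)\xi=0$. Subtracting $\omega\times x$ preserves this, because $\eta$ is even. Next,
\[
\int\nabla\times\big((\omega\times x)\times b\big)\cdot b^e\longrightarrow\int b^{\omega\times e_3}\cdot b^e=\|b^{e_3}\|^2(\omega\times e_3)\cdot e\qquad\text{as }\delta\to0,
\]
with equality for $\delta=0$. After decreasing $\delta_0$, we can therefore choose $\omega\perp e_3$ so that \eqref{orth} holds as well. We now fix $\delta$, and let all constants depend on it but not on $\ep$.

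Put $\mu_1=\nabla\cdot(\rho_1\xi)$. We claim that
\begin{equation}\label{claim}
\N\le C(\F+\ep^2\M),\qquad \|\xi\cdot\nabla p_1\|+\|\mu_1\|\le C(\F+\M).
\end{equation}
For $\delta=0$ this follows from \eqref{Fc} and \eqref{i3}, since $v=\dot\eta_0u$, $\mu_1=0$ and $\xi\cdot\nabla p_1=-X$.

Let $\delta>0$. An axisymmetric function $g$ satisfies
\begin{equation}\label{axi}
\xi\cdot\nabla g=\alpha_gu+(\partial_zg-z\alpha_g)w,\qquad \alpha_g=\frac{\partial_sg}s=\int_0^1t\,(\partial_1^2g+\partial_2^2g)(tx_1,tx_2,z)\,dt .
\end{equation}
For $g=\eta_0$ the coefficient of $w$ is zero and $\alpha_g=\dot\eta_0$. So \eqref{eqbound} gives $v=\alpha_\eta(u+kw)$ in $\BB_{r_2}$, with $|\alpha_\eta|\ge c$ and $\|k\|_{C^1}\le C\ep^2$. Lemma \ref{wlem} with $(a,a')=(r_1,r_2)$ and \eqref{Fc} yield $\|w\|_{r_1}\le C(\F+\M)$. The first bound in \eqref{claim} follows from $u=v/\alpha_\eta-kw$. The second follows from \eqref{axi} with $g=p_1$ and $g=\rho_1$.

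Inserting \eqref{eq} into \eqref{Eg}, we find
\[
E^g=\F^2-\int\mu\V\mu+\ep^2\int\big\{\gamma p_1D^2+(\xi\cdot\nabla p_1)D+v\mu_1-2\mu\V\mu_1\big\}-\ep^4\int\mu_1\V\mu_1 .
\]
Propositions \ref{mag} and \ref{gas}, together with \eqref{Fc} and \eqref{claim}, now give
\[
E\ge c(\F^2+\ep^2\M^2)-C\ep^2\F(\F+\M)-C\ep^4\M^2\ge(c-C\ep)(\F^2+\ep^2\M^2).
\]
Finally, $P'v+\gamma PD=(P'/P'')\mu+(\gamma-\Gamma)PD$ and $(P'/P'')^2=\Gamma P/P''$. With \eqref{Fc} and \eqref{claim}, this shows that $[\xi]^2\le C(\F^2+\ep^2\M^2)$. Hence \eqref{coercive} holds for small $\ep$. The exterior field in Theorem \ref{main} is given by \eqref{dipole}.
\end{proof}

\section{Appendix: Construction of the steady state}

We prove Lemma \ref{equil} for fixed $\delta>0$. A function is called symmetric if it is axisymmetric and even in $z$.

\subsection{The gravitational potential}

This step uses the implicit function theorem, as is customary for rotating stars, see \cite{JSW}. For symmetric $\eta,q\in C(\overline\BB_{2R})$ consider
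\begin{equation}\label{poisson}
\eta=\eta_0(0)+\V_0\big(P'(\eta)+q\big),\qquad \V_0\mu:=\V\mu-(\V\mu)(0).
\end{equation}
This equation is $C^1$ in $(\eta,q)$ and is solved by $(\eta_0,0)$. Its linearization in $\eta$ is $\varphi\mapsto\varphi-\V_0(P''(\eta_0)\varphi)$, a compact perturbation of the identity.

Let $\varphi$ lie in the kernel. Its spherical mean is a regular radial solution of $\Delta\varphi+4\pi P''(\eta_0)\varphi=0$ which vanishes at the origin, so the mean is zero. Then $\varphi=\V(P''(\eta_0)\varphi)$ gives equality in Lemma \ref{nonradial}, and $\varphi=e\cdot\nabla\eta_0$. Since $\varphi$ is even, it vanishes.

Thus \eqref{poisson} has a solution $\eta[q]$ near $\eta_0$, Lipschitz in $q$, for small $q$. We extend it to $\R^3$ by \eqref{poisson}; it is negative outside $\BB_{2R}$. The kernel of $\V$ and interior Schauder estimates give
\begin{equation}\label{sch}
\|\eta-\eta_0\|_{C^1(\R^3)}+\|\eta-\eta_0\|_{C^{4,1/2}(\overline\BB_{r_2})}\le C\|q\|_{C^{2,1/2}}
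\end{equation}
when the right side is small.

\subsection{The force balance}

By \eqref{curl}, the state \eqref{eq} solves \eqref{steady} provided that
\begin{equation}\label{bal}
dp_1-\rho_1\,d\eta=-h\,d\Psi .
\end{equation}
The right side is smooth and supported in a shell $\{2r_*\le r\le r_0\}$ with $r_*>0$. Let $\eta=\eta[q]$. By \eqref{sch} and $\eta_0'<0$, there is a $C^{4,1/2}$ embedding $\Theta$ of $\{r_*\le r\le r_1\}$, close to the identity, which preserves rays from the origin and satisfies $\eta\circ\Theta=\eta_0$.

The form $\Theta^*(-h\,d\Psi)=a_1\,dr+a_2\,d\theta$ is axisymmetric and of class $C^{3,1/2}$. Its restriction to each sphere is closed. Hence the primitive $\Pi=\int_0^\theta a_2\,d\theta'$ is $C^{3,1/2}$, also on the axis. Define
\[
p_1\circ\Theta=\Pi,\qquad \rho_1\circ\Theta=(\partial_r\Pi-a_1)/\eta_0' .
\]
These functions are symmetric and solve \eqref{bal}. They vanish near both boundary spheres, so they extend by zero, with support in $\BB_{r_1}$ and $\|p_1\|_{C^{3,1/2}}+\|\rho_1\|_{C^{2,1/2}}\le C_\delta$.

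\subsection{The fixed point}

Let $\mathcal K$ be the set of symmetric $q$, supported in $\overline\BB_{r_1}$, with $\|q\|_{C^{2,1/2}}\le\ep$. It is convex and compact in $C^0$. For small $\ep$, the map $q\mapsto\ep^2\rho_1$ sends $\mathcal K$ into itself. It is continuous, because uniform convergence of $\eta[q_j]$ and \eqref{sch} imply convergence in $C^4(\overline\BB_{r_2})$. Schauder's theorem gives a fixed point $q=\ep^2\rho_1$.

For this $q$, \eqref{poisson} says that $\nabla\Phi=-\nabla\eta$, and \eqref{sch} gives \eqref{eqbound}. Since $P(\eta)$ and $P'(\eta)$ are bounded below on $\BB_{r_1}$, both $p$ and $\rho$ are positive exactly on $\{\eta>0\}$. This proves Lemma \ref{equil}.

\end{document}
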